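\documentclass{amsart}
\usepackage{amssymb}
\def\bQ{\mathbb Q}
\def\bR{\mathbb R}
\def\bC{\mathbb C}
\def\cD{\mathcal D}
\def\cE{\mathcal E}
\def\cH{\mathcal H}
\def\cR{\mathcal R}
\def\fd{\mathfrak d}
\def\fe{\mathfrak e}
\def\fm{\mathfrak m}
\def\fn{\mathfrak n}
\def\s{\sigma}
\def\ra{\rightarrow}
\def\hS{\widehat S_{\sigma}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pt}{Pt}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Higher scissors congruence in the plane]{The higher scissors congruence groups\\ of the Euclidean plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

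\begin{abstract}
The classification of polygons by area is the computation of $K_0$ in Zakharevich's scissors congruence $K$-theory. Malkiewich posed the problem of computing the higher groups and solved it in dimension one. We treat the Euclidean plane. Each $K_m(E^2)$ is shown to be a sum of modules over rings of symmetric tensors of real numbers. We express the completions of these modules, at all points, through logarithmic jets of rotations and the Koszul homology of power sums. This gives a complete system of invariants in every degree, and the isomorphism type of every $K_m(E^2)$. In degrees $2$ and $3$ we obtain closed formulas. For instance $K_2(E^2)$, the Schur multiplier of the scissors automorphism group of a polygon, is the sum of $\Omega^2_{\bR/\bQ}$ and the exterior square of the space of Dehn invariants of polyhedra.
\end{abstract}
\maketitle

\section{Introduction and main results}

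Zakharevich \cite{zak} realized the scissors congruence group of a geometry $X$ as the bottom homotopy group $K_0(X)$ of a spectrum; cf. \cite{dupont} for the classical theory. While $K_0(X)$ tells whether two polytopes are scissors congruent, the higher groups $K_m(X)$ carry information about the congruences themselves. Malkiewich \cite[Problem 1.3]{malk} asked for a computation of these groups, as a higher form of Hilbert's third problem. He found them in dimension one and translated the general case into group homology. Trace maps out of these groups were constructed in \cite{trace} and studied for the line in \cite{lemann}. For the Euclidean plane $E^2$, Kupers, Lemann, Malkiewich, Miller and Sroka \cite[\S 1.1]{klmms} reduced the problem to the homology of the discrete group $O(2)$ with coefficients in the exterior powers of $\bR^2$ over $\bQ$. The purpose of this paper is to compute that homology. To our knowledge none of the groups $K_m(E^2)$, $m\geq 2$, had been determined.

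Let us first state the reduction. All groups are discrete, and unadorned tensor products and exterior powers are taken over $\bQ$. Let $V=\bR^2=\bC$, let $T=\{t\in\bC;\ |t|=1\}$ be the rotation group, and set
$$H^{(p)}_n=H_n(T,\Lambda^{2p}V),\ \ \ p\geq 1.$$
Let $\tau$ be $(-1)^p$ times the involution of $H^{(p)}_n$ induced by a reflection. Then
\begin{equation}\label{split}
K_m(E^2)=\bigoplus_{p\geq 1}K_m^{(p)},\ \ \ K_m^{(p)}=\{\xi\in H^{(p)}_{m+2-2p};\ \tau\xi=(-1)^{p+1}\xi\}.
\end{equation}

Our answer involves the Dehn invariants of three-dimensional polyhedra. Let $U=\bR/\pi\bQ=T\otimes\bQ$ be the space of angles and let $\Omega^j=\Omega^j_{\bR/\bQ}$. The logarithmic derivative of a rotation is the additive map
$$\omega:U\ra\Omega^1,\ \ \ \omega(\theta)=\cos\theta\,d\sin\theta-\sin\theta\,d\cos\theta.$$
Let $\cD$ be the kernel of the induced $\bR$-linear map $\bR\otimes U\ra\Omega^1$. By the work of Sydler \cite{sydler} and Jessen \cite{jessen}, $\cD$ is the set of Dehn invariants of polyhedra in $E^3$. Let $S_p\subset\bR^{\otimes p}$ be the ring of symmetric tensors and $M_p\subset\bR^{\otimes p}$ the $S_p$-module of antisymmetric tensors. Finally set
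$$N_p=(S_p\otimes U)\cap(\bR^{\otimes(p-1)}\otimes\cD),\ \ \ \ \fd=\ker(S_2\ra\bR),$$
where $S_2\ra \bR$ is multiplication. So $N_1=\cD$.

\begin{definition}
A {\it point} is a ring homomorphism $\s:S_p\ra\bC$. Since $\bR^{\otimes p}$ is integral over $S_p$, a point is given by $p$ unordered field embeddings $\bR\ra\bC$. We write $\s=p_1[\s_1]+...+p_r[\s_r]$ with the $\s_j$ distinct, and we put $W_j=\Omega^1\otimes_{\bR,\s_j}\bC$. Extend $\s_j$ to a $\bC$-algebra map $\bR\otimes\bC\ra\bC$, with kernel $\fn_j$. For $t=\cos\theta\otimes 1+\sin\theta\otimes i$ the {\it logarithmic jet} of $\theta$ at $\s$ is
$$\big(\log (t/\s_j(t))\big)_j\in\bigoplus_j\fn_j/\fn_j^{p_j+1}.$$
We denote by $\cD_{\s}$ the kernel of the resulting $\bC$-linear map on $\bC\otimes U$.
\end{definition}

\begin{definition}
Let $W$ be a complex vector space and $q\geq 1$. Let $A(q,W)$ be the $q$-th tensor power, over $\bC$, of the polynomial ring $\Sym W$. Let $S(q,W)$ and $M(q,W)$ be its symmetric and antisymmetric parts. For $f\in \Sym W$ let $\psi(f)=f^{(1)}+...+f^{(q)}$ be the power sum, where $f^{(a)}$ is $f$ placed in the $a$-th factor. Put $\Gamma(q,W)=\bigoplus_{d=1}^q\Sym^dW$. We denote by $\cH_*(q,W)$ the homology of the Koszul complex
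$$\Lambda^*_{\bC}\Gamma(q,W)\otimes_{\bC} M(q,W)\otimes_{\bC} M(q,W)$$
in which $g\in\Gamma(q,W)$ acts by $\psi(g)\otimes 1-1\otimes\psi(g)$. The involution $\tau$ acts on this complex by $-1$ on $\Gamma(q,W)$ and by exchanging the last two factors.
\end{definition}

By Weyl's theorem \cite[II.3]{weyl} the $\psi(g)$, $g\in\Gamma(q,W)$, generate $S(q,W)$. So the two actions of $S(q,W)$ on $\cH_*(q,W)$ agree. For a point $\s$ let $S_{\s}$ and $\cH_{\s}$ be the tensor products, over $\bC$, of the $S(p_j,W_j)$ and of the $\cH_*(p_j,W_j)$ respectively. Let $\hS$ be the ring of formal sums of homogeneous elements of $S_{\s}$ that involve only finitely many variables in all. Our first result covers all degrees.

\begin{theorem}\label{main}
The groups $H_n^{(p)}$ and $K_m^{(p)}$ are naturally $S_p$-modules. For every point $\s$ there is a flat homomorphism $S_p\ra\hS$, given by Taylor expansion, and an isomorphism of graded $\hS$-modules
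$$H^{(p)}_*\otimes_{S_p}\hS\simeq(\Lambda^*_{\bC}\cD_{\s}\otimes_{\bC}\cH_{\s})\otimes_{S_{\s}}\hS$$
which commutes with $\tau$, where $\tau=-1$ on $\cD_{\s}$. An element of $K_m^{(p)}$ is zero if and only if its image in the right hand side is zero for every $\s$.
\end{theorem}

So the classes in $K_m(E^2)$ are separated by invariants built from angles, field embeddings, and iterated derivations of $\bR$. From this local description we deduce global formulas.

\begin{theorem}\label{secondary}
There are natural isomorphisms as follows.

1) $K_2(E^2)\simeq\Lambda^2_{\bR}\cD\oplus\Omega^2$.

2) $K_3(E^2)\simeq(\fd\otimes U)\cap(\bR\otimes\cD)$, the intersection being taken in $\bR\otimes\bR\otimes U$.

3) $K^{(p)}_{2p-2}$ is $\Sym^2_{S_p}M_p$ for $p$ odd and $\Lambda^2_{S_p}M_p$ for $p$ even.

4) Let $\mu\in M_p$ and $\delta=\mu^2\in S_p$. Then $H_n^{(p)}[1/\delta]\simeq(\Lambda^n_{S_p}N_p)[1/\delta]$, with $\tau$ acting by $(-1)^n$. In particular $K^{(1)}_m$ is $\Lambda^m_{\bR}\cD$ for $m$ even and $0$ for $m$ odd.
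\end{theorem}

For a polygon $P$ let $\Aut(P)$ be the group of scissors congruences from $P$ to itself, i.e. of invertible piecewise isometries. Let $K^+_m(E^2)$ be the $K$-groups obtained by allowing only orientation preserving isometries.

\begin{corollary}\label{coro}
\

1) $K_1(E^2)=0$. For every other $m\geq 0$ the group $K_m(E^2)$ is a $\bQ$-vector space of dimension $2^{\aleph_0}$.

2) For any nonempty polygon $P$ the integral homology groups $H_2(\Aut(P))$ and $H_3(\Aut(P))$ are the groups in assertions 1) and 2) of Theorem \ref{secondary}.

3) There is an exact sequence $0\ra\cD\ra K_1^+(E^2)\ra\Lambda^2\bR\ra 0$.
\end{corollary}

\begin{remark}\

1) The odd $K$-groups of the Euclidean line all vanish \cite[Theorem 1.4]{malk}. For the plane only the first one does. The equality $K_1(E^2)=0$ is the planar case of a conjecture of Zakharevich, cf. \cite[\S 1.1]{klmms}. It uses only the easy case $p=1$, and our main concern is with $m\geq 2$.

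2) For $m\geq 4$ our description is local and depends on choices. Each graded piece of $\cH_*(q,W)$ is the homology of an explicit finite complex of polynomial functors of $W$. For $q=1$ the homology is $\Sym W$, in degree $0$. For $q=2$ it is governed by the Littlewood complexes of $O(2)$, whose homology was found by Sam, Snowden and Weyman \cite{ssw}; the part we need is proved directly in Lemma \ref{quadrics}. We have no closed formula for $q\geq 3$. Already the space of minimal generators of $\cH_0(q,W)$ is the tensor square of the alternating part of the diagonal coinvariant ring. For $\dim W=2$ that part has dimension the $q$-th Catalan number \cite{haiman}, and for general $W$ we know of no formula.

3) The use of dilations and of central elements to split and kill homology is taken from Dupont and Sah \cite{dupont,ds}. The link between homology of rotation groups and K\"ahler differentials goes back to \cite{jessen,cath,ds}. The additional step here is to regard the homology as a module over $S_p$ and to study it one point at a time.
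\end{remark}

Section 2 recalls the homological description of $K_m(E^2)$ and proves (\ref{split}). Section 3 contains the proofs of Theorems \ref{main} and \ref{secondary} and of Corollary \ref{coro}.

\section{Review of scissors congruence $K$-theory}

Let $G=V\rtimes O(2)$ and $G^+=V\rtimes T$. Let $\Pt$ be the $\bQ$-vector space generated by polygons, modulo the relations expressing a polygon as the sum of the pieces of a dissection. Isometries act by $g[P]=[gP]$. We use two results from the literature.

First, by \cite[Theorem 1.6]{malk}, the groups $K_m(E^2)$ and $K^+_m(E^2)$ are $\bQ$-vector spaces and
\begin{equation}\label{thom}
K_m(E^2)\simeq H_m(G,\Pt),\ \ \ \ K^+_m(E^2)\simeq H_m(G^+,\Pt).
\end{equation}
Second, by \cite[\S 1.1]{klmms}, for any nonempty polygon $P$ the integral homology of $\Aut(P)$ is the free graded commutative algebra on $\bigoplus_{m\geq 1}K_m(E^2)$, with $K_m$ in degree $m$.

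We will also use repeatedly that a central element of a group, acting on the coefficients, induces the identity on homology. The first assertion of the next lemma is the reduction in \cite{klmms}. For completeness we prove it, by the method of \cite{dupont}.

\begin{lemma}\label{reduce}
\

1) The decomposition (\ref{split}) holds.

2) $K^+_m(E^2)$ is a direct sum of groups $K_m^{+,(p)}$, $1\leq p\leq m/2+1$. We have $K_m^{+,(p)}\simeq H^{(p)}_{m+2-2p}$ for $m\geq 2p$, and there are exact sequences
$$0\ra H_1^{(p)}\ra K^{+,(p)}_{2p-1}\ra\Lambda^{2p}\bR\ra H_0^{(p)}\ra K_{2p-2}^{+,(p)}\ra 0$$
in which $\Lambda^{2p}\bR\ra H_0^{(p)}$ is induced by the inclusion $\bR\subset V$.
\end{lemma}

{\it Proof}. For a set $X$ let $I_X$ be the kernel of the augmentation $\bQ[X]\ra\bQ$. Taking oriented boundaries gives a sequence of $G$-modules
\begin{equation}\label{tits}
0\ra\Pt\ra\bigoplus_LI_L\otimes\det\ra I_V\otimes\det\ra 0,
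\end{equation}
where $L$ runs through all lines. It is exact, because finitely many points, segments and polygons are subcomplexes of some triangulation of a large triangle. The dilation $z\mapsto 2z$ normalizes $G$ and acts on (\ref{tits}).

We have $H_l(V,I_V)=H_{l+1}(V,\bQ)=\Lambda^{l+1}V$, and the dilation acts on this space by $2^{l+1}$. So the Hochschild--Serre spectral sequence for $V\subset G^+$ degenerates and splits canonically. The element $-1\in T$ kills the homology of the odd exterior powers. Hence
$$H_{m+1}(G^+,I_V)=\bigoplus_{p\geq 1}H^{(p)}_{m+2-2p},$$
with the dilation acting on the $p$-th summand by $2^{2p}$.

The stabilizer in $G^+$ of the real axis is $\bR\rtimes\{\pm1\}$. By Shapiro's lemma the $m$-th homology of $G^+$ with coefficients in the middle term of (\ref{tits}) is $\Lambda^{m+1}\bR$ for $m$ odd and $0$ for $m$ even. Assertion 2) follows from (\ref{thom}) by splitting the long exact sequence of (\ref{tits}) into eigenspaces of the dilation.

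The homology of $G$ is the part of the homology of $G^+$ fixed by the reflection $z\mapsto\bar z$. This reflection centralizes $\bR\rtimes\{\pm 1\}$ and acts by $-1$ on $I_{\bR}\otimes\det$. So the middle term of (\ref{tits}) is acyclic for $G$. Thus $K_m(E^2)=H_{m+1}(G,I_V\otimes\det)$, which is the $(-1)$-eigenspace of the reflection on $H_{m+1}(G^+,I_V)$. This gives 1). \qed

\section{Proofs of Theorems \ref{main} and \ref{secondary}}

Fix $p$ and write $A=\bR^{\otimes p}$, $S=S_p$, $M=M_p$. Let $k=\bQ(i)$, so that $\bC=\bR\otimes k$. For $z\in\bC$ let $\nu(z)\in S\otimes k$ be the $p$-th tensor power of $z$ over $k$. Set
$$R=S\otimes S\otimes k,\ \ \ E=M\otimes M\otimes k,\ \ \ J=\ker(R\ra S\otimes k).$$
We let $t\in T$ act on $E$ by multiplication with $\nu(t)\otimes\nu(t)^{-1}\in R$.

\begin{lemma}\label{weights}
We have $H_n^{(p)}\otimes k=H_n(T,E)$. The involution $\tau$ is induced by $t\mapsto t^{-1}$ and by the exchange of the two factors $M$. The conjugation of $k$ is induced by the identity of $T$ and by
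$$\gamma(m\otimes m'\otimes c)=(-1)^pm'\otimes m\otimes\bar c.$$
\end{lemma}

{\it Proof}. The map $z\otimes c\mapsto(cz,c\bar z)$ is a $k$-linear isomorphism $V\otimes k\simeq\bC\oplus\bC$. A rotation $t$ acts on the target by $(t,t^{-1})$. The reflection acts by $(z,z')\mapsto(z',z)$, and the conjugation of $k$ by $(z,z')\mapsto(\bar z',\bar z)$. We get
$$\Lambda^{2p}V\otimes k=\bigoplus_{a+b=2p}\Lambda^a_k\bC\otimes_k\Lambda^b_k\bC.$$
The rotation $t_0=(3+4i)/5$ lies in $k$ and has infinite order. It acts on the $(a,b)$ summand by the scalar $t_0^{a-b}$. So only the summand with $a=b=p$ has homology, and antisymmetrization identifies this summand with $E$. \qed

\begin{lemma}\label{diagonal}
The elements $\nu(t)\otimes\nu(t)^{-1}-1$, $t\in T$, generate the ideal $J$.
\end{lemma}

{\it Proof}. Let $J'\subset J$ be the ideal they generate, and let $\alpha,\beta:S\otimes k\ra R/J'$ be the two natural maps. Then $\alpha(\nu(t))=\beta(\nu(t))$ for $t\in T$. Take $t=(1+ica)/(1-ica)$ with $a\in\bR$, $c\in\bQ$. We get
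$$\alpha(\nu(1+ica))\,\beta(\nu(1-ica))=\beta(\nu(1+ica))\,\alpha(\nu(1-ica)).$$
Both sides are polynomials in $c$. Comparing the coefficients of $c$ we find that $\alpha$ and $\beta$ agree on the power sum $a^{(1)}+...+a^{(p)}$. Now $S$ is spanned by the tensors $a^{\otimes p}$, so by Newton's identities it is generated by the power sums. Hence $\alpha=\beta$, i.e. $J'=J$. \qed

\medskip

Since $T$ is abelian, Lemma \ref{diagonal} shows that $J$ kills $H_n(T,E)$. So this group is an $S\otimes k$-module. An element $s\in S$ acts as $\frac12(s\otimes 1+1\otimes s)$, which commutes with $\tau$ and $\gamma$. This defines the $S$-module structures on $H_n^{(p)}$ and $K_m^{(p)}$.

Now fix a point $\s=\sum p_j[\s_j]$. The $\bQ$-vector space $\bR$ is not a finite union of proper subspaces. So there is a transcendental number $b_0$ whose images $\s_j(b_0)$ are distinct. Extend it to a transcendence basis $(b_{\alpha})$ of $\bR$ over $\bQ$. The elements $X_{j\alpha}=db_{\alpha}\otimes 1$ form a basis of $W_j$.

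Let $A_{\s}$ and $M_{\s}$ be the tensor products, over $\bC$, of the $A(p_j,W_j)$ and of the $M(p_j,W_j)$. Put $\Gamma=\bigoplus_j\Gamma(p_j,W_j)$, and let $\Sigma_{\s}=\prod_j\Sigma_{p_j}$, a subgroup of the symmetric group $\Sigma_p$. The letter $I$ will denote a finite set of indices containing $0$. A subscript $I$ means that only the variables $X_{j\alpha}$ with $\alpha\in I$ are allowed. A hat means that we complete with respect to the degree for each $I$ and then take the union over $I$. Set
$$\cR=(S_{\s}\otimes_{\bC}S_{\s})^{\wedge},\ \ \ \cE=(M_{\s}\otimes_{\bC}M_{\s})^{\wedge}.$$
By Hensel's lemma there is a unique ring homomorphism $\phi_j:\bR\ra(\Sym W_j)^{\wedge}$ with constant term $\s_j$ and with $\phi_j(b_{\alpha})=\s_j(b_{\alpha})+X_{j\alpha}$. This is the Taylor expansion. Using $\phi_j$ on $p_j$ of the tensor factors, and the inclusion $k\subset\bC$, we obtain maps $A\ra\widehat A_{\s}$, $S\ra\hS$, $R\ra\cR$ and $E\ra\cE$.

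\begin{lemma}\label{flat}
\

1) The ring $\hS$ is local, and it is flat over $S$ and over $S_{\s}$. The induced map from $S$ to its residue field is $\s$.

2) For any $\Sigma_p$-equivariant $A$-module $Y$ we have $Y^{\Sigma_p}\otimes_S\hS=(Y\otimes_A\widehat A_{\s})^{\Sigma_{\s}}$.

3) The ring $\cR$ is flat over $R$, and we have $E\otimes_R\cR=\cE$ and $\cR/J\cR=\hS$. The same holds with $R,E,J$ replaced by $S_{\s}\otimes_{\bC}S_{\s}$, $M_{\s}\otimes_{\bC}M_{\s}$, and the kernel of multiplication.

4) The maps $\phi_j$ identify $\bigoplus_j\fn_j/\fn_j^{p_j+1}$ with $\Gamma$.
\end{lemma}

{\it Proof}. The field $\bR$ is the filtered union of its subrings $B$ that are \'etale over $\bQ[b_{\alpha};\ \alpha\in I]$ for some $I$. For such a $B$ the $\s_j$ are distinct points of $\operatorname{Spec}(B\otimes\bC)$. The map $\phi_j$ identifies the completed local ring at $\s_j$ with $\bC[[X_{j\alpha};\ \alpha\in I]]$. This gives 4).

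Let $A_B=B^{\otimes p}\otimes\bC$ and $S_B=A_B^{\Sigma_p}$, and let $\widehat S_B$ be the completion of $S_B$ at $\s$. The ring $A_B$ is finite over the Noetherian ring $S_B$. The points above $\s$ form one orbit, with stabilizer $\Sigma_{\s}$. Hence
$$A_B\otimes_{S_B}\widehat S_B=\prod_{\Sigma_p/\Sigma_{\s}}\widehat A_{\s,I}.$$
In characteristic zero invariants commute with base change, so $\widehat S_B=\widehat S_{\s,I}$. Completions of Noetherian rings are flat. Passing to the limit over $B$ we get 1), and also $A\otimes_S\hS=\prod_{\Sigma_p/\Sigma_{\s}}\widehat A_{\s}$. Tensoring this equality with $Y$ and taking invariants gives 2). Assertion 3) follows in the same way from the action of $\Sigma_p\times\Sigma_p$ on $A_B\otimes_{\bC}A_B$ and the exactness of completion. \qed

\medskip

The residue fields of $S$ have characteristic zero and at most $2^{\aleph_0}$ elements, so they embed in $\bC$. Hence every prime of $S$ is the kernel of a point. By Lemma \ref{flat} the ring $\hS$ is faithfully flat over the localization of $S$ at $\ker \s$. We obtain the following {\it local principle}: the vanishing of an element, the injectivity of a map, and the equality of two submodules can all be checked after applying $\otimes_S\hS$ for every $\s$.

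Extend $\phi_j$ and $\s_j$ $k$-linearly to $\bC=\bR\otimes k$. For $t\in T$ set
$$\ell(t)=\big(\log(\phi_j(t)/\s_j(t))\big)_j\in\bigoplus_j(\Sym W_j)^{\wedge}.$$
This extends to a $\bC$-linear map $\ell$ on $\bC\otimes U$. Let $\bar\ell:\bC\otimes U\ra\Gamma$ be its truncation, whose kernel is $\cD_{\s}$.

\begin{lemma}\label{jets}
For every $g\in\Gamma_I$ there is $u\in\bC\otimes U$ such that $\bar\ell(u)=g$ and $\ell(u)$ involves only variables with index in $I$.
\end{lemma}

{\it Proof}. Let $F=\bQ(b_{\alpha};\ \alpha\in I)$. Truncating the $\phi_j$ we get a ring homomorphism $\phi:F\ra\bC^r\oplus\Gamma_I$, where the target is the product of the truncated polynomial rings. Its image spans the target over $\bC$, by the Chinese remainder theorem. Let $a\in F$ and write $\phi(a)=s+n$ with $s\in\bC^r$, $n\in\Gamma_I$. For $c\in\bQ$ put $t_c=(1+ica)/(1-ica)$. Then $\ell(t_c)$ involves only variables with index in $I$, and
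$$\bar\ell(t_c)=\log\Big(1+\frac{icn}{1+ics}\Big)-\log\Big(1-\frac{icn}{1-ics}\Big).$$
Since $n$ is nilpotent this is a rational function of $c$. Its derivative at $c=0$ is $2in$. So a linear form on $\Gamma_I$ that vanishes on all the $\bar\ell(t_c)$ vanishes on $n$. As $a$ varies the elements $n$ span $\Gamma_I$, hence so do the $\bar\ell(t_c)$. \qed

\medskip

For $f=(f_j)$ write $\psi(f)=\sum_j\psi(f_j)\in\hS$. For $s\in\hS$ write $\Delta s=s\otimes1-1\otimes s\in\cR$. Define an $\cR$-linear map
$$\lambda:\cR\otimes U\ra\cR,\ \ \ \lambda(u)=\Delta\psi(\ell(u)).$$
Given a free $\cR$-module $F$ and a linear form $\rho:F\ra\cR$, we denote by $H_*(F,\rho)$ the homology of the Koszul complex $\Lambda^*_{\cR}F\otimes_{\cR}\cE$.

\begin{lemma}\label{koszul}
There is a canonical isomorphism $H_n^{(p)}\otimes_S\hS\simeq H_n(\cR\otimes U,\lambda)$. It commutes with $\tau$, which acts on the right by $-1$ on $U$ and by exchanging the factors of $\cR$ and of $\cE$.
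\end{lemma}

{\it Proof}. Since $J$ kills $H_n(T,E)$, Lemmas \ref{weights} and \ref{flat} give
$$H_n^{(p)}\otimes_S\hS=H_n(T,E)\otimes_R\cR=H_n(T,\cE).$$
The image of $\nu(t)$ in $\hS$ is a nonzero constant times $\exp\psi(\ell(t))$. So $t$ acts on $\cE$ by $\exp\lambda(t)$. The torsion subgroup of $T$ acts trivially, and hence $H_n(T,\cE)=H_n(U,\cE)$.

Let $Q=\Sym(\bC\otimes U)$. Let $\widehat Q$ be the union of the power series rings on the finite dimensional subspaces of $\bC\otimes U$. Then $\lambda$ makes $\cE$ a $\widehat Q$-module. Consider the inclusion $Q\ra\widehat Q$ and the map $\bC[U]\ra\widehat Q$, $u\mapsto e^u$. Each is a filtered limit of completions of Noetherian rings at their augmentation ideals. So each is flat and extends the augmentation ideal to that of $\widehat Q$. Therefore
\begin{equation}\label{tor}
\Tor_n^{\bC[U]}(\bC,\cE)=\Tor_n^{\widehat Q}(\bC,\cE)=\Tor_n^{Q}(\bC,\cE).
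\end{equation}
The last group is the Koszul homology. All these identifications are compatible with $u\mapsto-u$. \qed

\begin{lemma}\label{basis}
Let $F'=\cR\otimes_{\bC}(\cD_{\s}\oplus\Gamma)$. Let $\lambda':F'\ra\cR$ be zero on $\cD_{\s}$ and $\Delta\psi$ on $\Gamma$. Then there is an $\cR$-linear isomorphism $\Theta:\cR\otimes U\ra F'$ which commutes with $\tau$ and satisfies $\lambda'\Theta=\lambda$.
\end{lemma}

{\it Proof}. Let $\fm_I$ and $\mathfrak M_I$ be the maximal ideals of the complete Noetherian local rings $\widehat S_{\s,I}$ and $\cR_I$. Let $J_I\subset\cR_I$ be the ideal generated by the $\Delta\psi(g)$, $g\in\Gamma_I$. The $\psi(g)$ generate a dense subalgebra of $\widehat S_{\s,I}$, all ideals are closed, and
$$\Delta(ss')=(s'\otimes 1)\Delta s+(1\otimes s)\Delta s'.$$
It follows that $\Delta\widehat S_{\s,I}\subset J_I$ and $\Delta(\fm_I^2)\subset\mathfrak M_IJ_I$. Moreover $S(p_j,W_j)$ is generated in degrees at most $p_j$. So $\psi(f)\in\fm_I^2$ whenever each $f_j$ has order greater than $p_j$ and involves only indices in $I$.

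Consequently, if $\ell(u)$ involves only indices in $I$, we can write
\begin{equation}\label{expand}
\lambda(u)=\Delta\psi(\bar\ell(u))+\sum_{g'}c(u,g')\,\Delta\psi(g'),\ \ \ c(u,g')\in\mathfrak M_I,
\end{equation}
where $g'$ runs through the monomials in $\Gamma_I$. The elements $\lambda(u)$ and $\Delta\psi(g')$ change sign under $\tau$. So after averaging we may assume the coefficients $c(u,g')$ are $\tau$-invariant.

For each monomial $g\in\Gamma$ let $I(g)$ consist of $0$ and the indices occurring in $g$. Choose $u_g$ as in Lemma \ref{jets}, and choose an expression (\ref{expand}) for it, in both cases with $I=I(g)$. Choose also a basis of $\cD_{\s}$ and an expression (\ref{expand}) for each of its members $u$. These $u$ and the $u_g$ together form a basis of $\bC\otimes U$. Set
$$\Theta(u_g)=g+\sum_{g'} c(u_g,g')g',\ \ \ \ \Theta(u)=u+\sum_{g'} c(u,g')g'.$$
Then $\lambda'\Theta=\lambda$, and $\Theta$ commutes with $\tau$.

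The endomorphism $g\mapsto\Theta(u_g)$ of $\cR\otimes_{\bC}\Gamma$ preserves each $\cR\otimes_{\bC}\Gamma_I$. There it is given by a finite matrix congruent to the identity modulo the maximal ideal. So it is bijective. Since $\Theta$ is block triangular, with the identity on $\cD_\s$ as its other diagonal block, $\Theta$ is bijective too. \qed

\medskip

The last lemma deals with double points. Let $W$ be a complex vector space and let $P=\Sym(W\oplus W)$. For $a\in W$ let $x_a,y_a\in P$ be the two copies of $a$, and for $a,b\in W$ let $e_{ab}=ab\in\Sym^2W$. Let $C=\Lambda_{\bC}^*(\Sym^2W)\otimes_{\bC}P$ be the Koszul complex with $e_{ab}\mapsto x_ax_b-y_ay_b$. Let $C'\subset C$ be the subcomplex of chains whose coefficients are odd in $x$ and odd in $y$. The involution $\tau$ exchanges $x$ and $y$ and sends $e_{ab}$ to $-e_{ab}$. We indicate its eigenspaces by the superscripts $\pm$. Put $\fe=\bigoplus_{d\geq 1}\Sym^{2d}W$, viewed as a space of polynomials in $x$.

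\begin{lemma}\label{quadrics}
\

1) The map $a\wedge b\mapsto x_ay_b-x_by_a$ is an isomorphism $\Lambda^2_{\bC}W\ra H_0(C')^-$. The substitution $y=x$ gives an isomorphism $H_0(C')^+\ra\fe$.

2) The substitution $y=x$ maps $H_1(C')^-$ isomorphically onto the kernel of
$$\fe\otimes_{\bC}\Sym^2W\ra\Omega^1_{\Sym W/\bC},\ \ \ f\otimes e_{ab}\mapsto f\,d(x_ax_b).$$
\end{lemma}

{\it Proof}. Put $u=x+y$ and $v=x-y$, so that $e_{ab}\mapsto\frac12(u_av_b+u_bv_a)$. Give $u,v,e_{ab}$ the bidegrees $(1,0),(0,1),(1,1)$. Then $\tau=(-1)^s$ in bidegree $(r,s)$. Let $\iota$ be the involution $y\mapsto-y$; it exchanges $u$ and $v$ and fixes $e_{ab}$. The complex $C'$ is the part of $C$ where $r+s$ is even and $\iota=-1$. The substitution $y=x$ reads $u=2x$, $v=0$. Write $H_n^{r,s}$ for the bigraded pieces of $H_n(C)$.

We have $H_0^{1,1}=\Lambda^2_{\bC}W$, with $\iota=-1$. The class of $u_au_bv_c$ is symmetric in $a,b$ and antisymmetric in $b,c$, hence zero. The same holds with $u$ and $v$ exchanged. So
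\begin{equation}\label{hzero}
H_0^{r,s}=0\ \ \text{for}\ \ r,s\geq 1,\ (r,s)\neq(1,1).
\end{equation}
Thus $H_0(C')$ is the sum of $H_0^{1,1}$ and the space of the $f(u)-f(v)$, $f\in\fe$. This proves 1).

For 2) we must examine the bidegrees with $r$ and $s$ both odd. Let $Z^{r,s}$ denote the $1$-cycles. Fix $s\geq 2$. By (\ref{hzero}) the image of $C_1^{*,s}\ra C_0^{*,s}$ is the tensor product of $\Sym^sW$ with the ideal of $\bC[u]$ generated by the variables. The source is a free $\bC[u]$-module generated in degree $r=1$, and the syzygies among the variables are generated by linear ones. So $Z^{*,s}$ is generated over $\bC[u]$ in degrees $r\leq 2$. Exchanging the roles of $u$ and $v$ we conclude that $Z^{r,s}=P^{r-2,s-2}Z^{2,2}$ for $r,s\geq 2$. Hence
\begin{equation}\label{hone}
H_1^{r,s}=H_0^{r-2,s-2}\cdot H_1^{2,2}\ \ \text{for}\ \ r,s\geq 2.
\end{equation}

We claim that $\iota=-1$ on $H_1^{2,2}$. Indeed the $\iota$-invariant part of $H_1^{2,2}$ is the middle homology of
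$$\Lambda^2_{\bC}(\Sym^2W)\ra\Sym^2W\otimes_{\bC}\Sym^2W\ra P.$$
So it is enough to see that $\Sym^2(\Sym^2W)\ra P$ is injective. Suppose a quadratic form on symmetric matrices vanishes at all matrices $xx^t-yy^t$. Taking $y=0$ shows that it vanishes at all $xx^t$. Then its polar form vanishes on all pairs $(xx^t,yy^t)$, so the form is zero. This proves the claim.

By (\ref{hzero}) and (\ref{hone}) we have $H_1^{r,s}=0$ for $r,s\geq 3$, unless $r=s=3$. By the claim $\iota=1$ on $H_1^{3,3}$. Also $H_1^{1,1}=0$. So $H_1(C')^-$ consists of the classes $\zeta-\iota\zeta$ with $\zeta\in\bigoplus H_1^{r,1}$, $r=3,5,...$. There are no boundaries in $C_1^{r,1}$. Hence the $\zeta$ are exactly the chains $\sum f_{ab}(u)e_{ab}$ with $f_{ab}\in\fe$ and $\sum f_{ab}(u)(u_av_b+u_bv_a)=0$. Reading $v_a$ as $du_a$, this is the kernel in the statement. Finally the substitution kills $\iota\zeta$ and sends $\zeta$ to $\sum f_{ab}(2x)e_{ab}$. \qed

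\bigskip

{\it Proof of Theorem \ref{main}}. The module structures were defined after Lemma \ref{diagonal}, and flatness is part of Lemma \ref{flat}. By Lemmas \ref{koszul} and \ref{basis} we have $H_*^{(p)}\otimes_S\hS\simeq H_*(F',\lambda')$, compatibly with $\tau$. Consider the tensor product of $\Lambda^*_{\bC}\cD_{\s}$, with zero differential, and the complexes defining the $\cH_*(p_j,W_j)$. The Koszul complex of $(F',\lambda')$ is obtained from it by the flat base change $S_{\s}\otimes_{\bC}S_{\s}\ra\cR$. The K\"unneth formula and Lemma \ref{flat}, 3) now give the required isomorphism. The last assertion is the local principle. \qed

\bigskip

{\it Proof of Theorem \ref{secondary}}. We begin with 3). By Lemma \ref{diagonal} we have $H_0(T,E)=(M\otimes_SM)\otimes k$. Its $\gamma$-invariant part is $i^p\Sym^2_SM\oplus i^{p+1}\Lambda^2_SM$. The involution $\tau$ acts on these two summands by $1$ and $-1$ respectively, and 3) follows.

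For the other assertions we introduce two $S$-linear maps. The multiplication map $E\ra S\otimes k$ is $T$-invariant. After scaling by $i^p$ it carries $\gamma$ to the conjugation of $k$. So it induces a map
$$\pi_n:H_n^{(p)}\ra H_n(T,S)=S\otimes\Lambda^nU.$$
The second map is
$$\omega_p:S\otimes U\ra(\Omega^1_{A/\bQ})^{\Sigma_p},\ \ \ s\otimes\theta\mapsto s\cdot(\omega(\theta)^{(1)}+...+\omega(\theta)^{(p)}).$$
The $p$ terms lie in different summands of $\Omega^1_{A/\bQ}$, and they are permuted by $\Sigma_p$. So $\ker\omega_p=N_p$.

We next describe these maps at a point $\s$. Let $\widehat\Omega$ be the free $\widehat A_{\s}$-module on the differentials of the variables. Define $\partial:\cR\ra\widehat\Omega$ by $s\otimes s'\mapsto s'ds$; its restriction to $J\cR$ is $\cR$-linear. Let $F$ be a free $\cR$-module with a linear form $\rho:F\ra J\cR$, and put $\overline F=F\otimes_{\cR}\hS$. The multiplication $\cE\ra\hS$ and the map $\partial$ give maps
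\begin{equation}\label{two}
H_n(F,\rho)\ra\Lambda^n_{\hS}\overline F,\ \ \ \ \partial\rho:\overline F\ra\widehat\Omega,
\end{equation}
which are compatible with isomorphisms of pairs $(F,\rho)$. For $(\cR\otimes U,\lambda)$ these are the base changes of $\pi_n$ and $\omega_p$, up to powers of $i$. For the first map this holds because (\ref{tor}) is natural in the module, and for trivial modules it is the usual identification $H_n(U,\bQ)=\Lambda^nU$. For the second it follows from Lemma \ref{flat}, 2) and the equality $\partial\lambda(t)=d\log\nu(t)$. By Lemma \ref{basis} we may therefore study $\pi_n$ and $\omega_p$ at $\s$ through the pair $(F',\lambda')$.

Assume first that all $p_j=1$. Then $\cE=\cR$ and $\Gamma=\bigoplus W_j$. The Koszul complex on $\Gamma$ is a resolution of $\hS$, and $\partial\lambda'$ maps $\hS\otimes_{\bC}\Gamma$ isomorphically onto $\widehat\Omega$. So $\ker\partial\lambda'=\hS\otimes_{\bC}\cD_{\s}$. The first map in (\ref{two}) identifies $H_n(F',\lambda')$ with the $n$-th exterior power of this direct summand, and $\tau$ acts on it by $(-1)^n$. Hence, at such a point, the maps
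$$\pi_n:H_n^{(p)}\ra S\otimes\Lambda^nU\ \ \ \text{and}\ \ \ \Lambda^n_SN_p\ra S\otimes\Lambda^nU$$
are injective and have the same image. An antisymmetric tensor vanishes whenever two of the embeddings coincide. So every point with $\s(\delta)\neq 0$ is of this kind, and 4) follows from the local principle. For its last sentence take $p=1$ and $\mu=1$.

From now on $p=2$. By (\ref{split}), 3) and 4) we have
$$K_2(E^2)=\Lambda^2_{\bR}\cD\oplus\Lambda^2_SM,\ \ \ \ K_3(E^2)=K_3^{(2)}=(H_1^{(2)})^-.$$
The module $M$ lies in the kernel of $\bR\otimes\bR\ra\bR$. Reducing modulo the square of this kernel we get an $S$-linear map
$$M\ra\Omega^1,\ \ \ a\otimes b-b\otimes a\mapsto a\,db-b\,da,$$
and hence a map $\kappa:\Lambda^2_SM\ra\Omega^2$. It remains to prove, at each point $\s$, the following two statements:

(a) $\kappa$ is bijective;

(b) $\pi_1$ maps $(H_1^{(2)})^-$ isomorphically onto $N_2\cap(\fd\otimes U)$.

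Let $\s=[\s_1]+[\s_2]$. The element $(b_0\otimes1-1\otimes b_0)^2$ of $\fd$ becomes a unit in $\hS$. So both sides of $\kappa$ vanish at $\s$, and (b) follows from the case treated above.

Let $\s=2[\s_1]$ and $W=W_1$. For $a\in W$ put $z_a=a^{(1)}+a^{(2)}$ and $x_a=a^{(1)}-a^{(2)}$. Then $S_{\s}$ and $M_{\s}$ consist of the polynomials in $z,x$ that are even, respectively odd, in $x$. By Lemma \ref{flat}, 2) we have $\fd\otimes_S\hS=\fe\hS$. Write $z',y$ for the copies of $z,x$ in the second factor of $\cR$. We have
$$\Delta\psi(a)=z_a-z_a',$$
$$2\Delta\psi(ab)=(x_ax_b-y_ay_b)+\tfrac12(z_b+z_b')(z_a-z_a')+\tfrac12(z_a+z_a')(z_b-z_b').$$
So after a triangular change of basis of $F'$, commuting with $\tau$, we may assume that $\lambda'$ sends $a\in W$ to $z_a-z_a'$ and $e_{ab}\in\Sym^2W$ to $x_ax_b-y_ay_b$. The Koszul complex on $\Gamma$ is then the base change of the tensor product of $C'$ with the Koszul resolution of $\bC[z]$ over $\bC[z,z']$. In particular $\cH_*(2,W)=\bC[z]\otimes_{\bC}H_*(C')$.

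By Lemma \ref{quadrics}, 1) the source of $\kappa$ at $\s$ is $(\hS/\fe\hS)\otimes_{\bC}\Lambda^2_{\bC}W$. So is the target. Since $b_{\alpha}\otimes 1-1\otimes b_{\alpha}$ expands to $x_{X_{1\alpha}}$ and maps to $-db_{\alpha}$ in $\Omega^1$, the map $\kappa$ is the identity in these terms. This proves (a).

For (b), note that $H_1(F',\lambda')^-$ is the base change to $\hS$ of
$$\bC[z]\otimes_{\bC}\big((\cD_{\s}\otimes_{\bC}H_0(C')^+)\oplus H_1(C')^-\big).$$
By Lemma \ref{quadrics} the first map in (\ref{two}) sends it isomorphically onto the base change of
\begin{equation}\label{image}
\bC[z]\otimes_{\bC}\big((\cD_{\s}\otimes_{\bC}\fe)\oplus\ker(\fe\otimes_{\bC}\Sym^2W\ra\Omega^1_{\Sym W/\bC})\big).
\end{equation}
On the other hand $\partial\lambda'$ kills $\cD_{\s}$, sends $a$ to $dz_a$, and sends $e_{ab}$ to $d(x_ax_b)$. The differentials $dz$ and $dx$ are independent. So the base change of (\ref{image}) is exactly the kernel of $\partial\lambda'$ on $\fe\overline{F'}$. This proves (b), and with it assertions 1) and 2). \qed

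\bigskip

{\it Proof of Corollary \ref{coro}}. By Theorem \ref{secondary}, 4) we have $K_1(E^2)=K_1^{(1)}=0$. By (\ref{split}) every $K_m(E^2)$ is a $\bQ$-vector space with at most $2^{\aleph_0}$ elements. Let $U_0\subset U$ be the span of the arguments of the nonzero Gaussian integers. It is infinite dimensional, by unique factorization in $\mathbb Z[i]$, and $\omega$ vanishes on it. So $S_p\otimes U_0\subset N_p$. For $m$ even it follows that $\Lambda^m_{\bR}\cD$ is a nonzero real vector space.

Let $m\geq 3$ be odd. Take $\mu=\sqrt2\otimes1-1\otimes\sqrt2$ and $\delta=\mu^2$. Then
$$K_m^{(2)}[1/\delta]=(\Lambda_{S_2}^{m-2}N_2)[1/\delta].$$
A wedge of independent elements of $U_0$ generates a copy of $S_2[1/\delta]$ in this module. The nonzero $\bR$-algebra $(\bR\otimes\bR)[1/\delta]$ is free over $S_2[1/\delta]$ with basis $1,\mu$. So $S_2[1/\delta]$ has $2^{\aleph_0}$ elements, and hence so does $K_m^{(2)}$. This proves 1).

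Since $K_1(E^2)=0$, the description of $H_*(\Aut(P))$ recalled in section 2 shows that it equals $K_*(E^2)$ in degrees $2$ and $3$. This proves 2).

For 3) apply Lemma \ref{reduce}, 2) with $p=1$. By Theorem \ref{secondary}, 4) we have $H_1^{(1)}=\cD$ and $H_0^{(1)}=\bR$. The projection $\Lambda^2V\ra H_0^{(1)}$ is a multiple of the area form, so it vanishes on $\Lambda^2\bR$. \qed

\end{document}
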